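# Lyapunov exponents of singular holomorphic foliations by curves in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a holomorphic foliation by curves on a compact complex manifold, with hyperbolic singularities and no foliation cycle. We prove that its holonomy cocycle is integrable with respect to every harmonic current, so that Lyapunov exponents exist. This answers a question of V.-A. Nguyên for generic foliations of $\mathbb P^n$ in all dimensions; he had settled the case of projective surfaces. On $\mathbb P^n$, in degree $d$, the exponents add up to $-(d+n)/(d-1)$. The main step is a decay rate for the mass of harmonic currents at the singular set. In dimension two the rate is exact.

## 1. Introduction

Let $X$ be a compact connected complex manifold of dimension $n\ge2$, with a Hermitian metric $g_X$. Let $\mathcal F$ be a holomorphic foliation by curves with finite nonempty singular set $E$ and canonical bundle $K_{\mathcal F}$. Put $X^*=X\setminus E$.

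A point $p\in E$ is *hyperbolic* if the eigenvalues $\lambda_1,\dots,\lambda_n$ of a local generating vector field are nonzero and $\lambda_i/\lambda_j\notin\mathbb R$ for $i\ne j$. We do not require linearizability. Set
$$\theta_p=\min_{i\ne j}|\arg(\lambda_i/\lambda_j)|\in(0,\pi),\qquad \delta_p=\frac{\theta_p}{\pi-\theta_p}.$$

A *harmonic current* is a positive $dd^c$-closed current $T$ of bidimension $(1,1)$ on $X$ that is tangent to $\mathcal F$ on $X^*$ and has no mass on $E$. Its trace measure is denoted $\|T\|$. A *foliation cycle* is a nonzero harmonic current that is closed.

When the leaves are hyperbolic, let $g_P$ be their Poincaré metric of curvature $-1$, let $dA_P$ be its area form, and put $\mu=T\wedge dA_P$. For a leafwise path $\gamma$, let $H_\gamma$ be the derivative of its holonomy. It acts on $N=TX^*/T\mathcal F$, which carries the quotient metric of $g_X$.

### The problem and previous results

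Nguyên asked whether Lyapunov exponents can be defined for harmonic currents of singular holomorphic foliations [N1, §1.1], [N4]. The difficulty is the integrability of the holonomy cocycle, which comes down to
$$\int|\log\operatorname{dist}(x,E)|^q\,d\mu(x)<\infty \tag{1.1}$$
for $q=1$.

* **Dimension two.** Nguyên [N1] obtained (1.1) with $q=1$ for Brody hyperbolic foliations with hyperbolic singularities on projective surfaces, when $T$ has no mass on invariant curves. His method intersects $T$ with algebraic curves. He computed the exponent in [N2]; on $\mathbb P^2$ it is $-(d+2)/(d-1)$. The dimension formula of Deroin–Dupont–Kleptsyn [DDK] relies on this integrability. Lequen [Le] studied exponents of currents carried by an invariant plane in $\mathbb P^3$.
* **Arbitrary dimension.** Dinh–Nguyên–Sibony [DNS1] obtained (1.1) for $q<1$ at linearizable singularities. Chen [C] recently proved the case $q=0$ for arbitrary isolated singularities on Kähler manifolds. Nguyên [N3] proved that Lelong numbers vanish at linearizable hyperbolic singularities, without a rate.
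* **No local rate exists.** Dinh–Wu [DW] showed that the density of a locally defined harmonic current at a hyperbolic singularity can tend to zero arbitrarily slowly.

To my knowledge, the case $q=1$ was open for generic foliations of $\mathbb P^n$ for every $n\ge3$.

### Results

**Theorem A.** *Suppose that all singularities of $\mathcal F$ are hyperbolic and that there is no foliation cycle. Then there is $\delta>0$ such that the following holds for every harmonic current $T$ of mass one and $0<r<1/2$.*

1. *$\|T\|\{\operatorname{dist}(\cdot,E)<r\}\le Cr^2|\log r|^{-\delta}$.*
2. *$\|T\|\{\operatorname{dist}(\cdot,x)<r\}\le C_Kr^2|\log r|^{-\delta-1/4}$ for $x$ in any compact set $K\subset X^*$.*

*The constants do not depend on $T$. If all singularities are linearizable, one can take $\delta=\min_{p\in E}\delta_p$. Moreover:*

3. *If $n=2$ and $\operatorname{supp}T$ meets $E$, then as $r\to0$,*
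$$\|T\|\{\operatorname{dist}(\cdot,E)<r\}\asymp r^2|\log r|^{-\delta_T},\qquad \delta_T=\min_{p\in E\cap\operatorname{supp}T}\delta_p,$$
*with constants depending on $T$.*

For a leafwise vector $v$ of Poincaré length one, let $H(v,t)$ be the holonomy derivative along the geodesic of length $t$ issued from $v$. Write $s_1\ge\dots\ge s_{n-1}$ for singular values. The line bundle $\det N$ extends to $X$ as $K_X^{-1}\otimes K_{\mathcal F}$.

**Theorem B.** *Under the same hypotheses all leaves are hyperbolic, and every harmonic current $T$ has the following properties.*

1. *Inequality (1.1) holds for $0\le q<1+\delta$.*
2. *The holonomy cocycle is integrable. That is, $x\mapsto\sup_\gamma\log^+\|H_\gamma^{\pm1}\|$ is dominated by a $\mu$-integrable function, where $\gamma$ ranges over leafwise paths from $x$ of Poincaré length at most one. The cocycle is also integrable over leafwise Brownian motion, in the sense of [N1, Theorem 1.1].*
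3. *There are leafwise constant functions $\chi_1\ge\dots\ge\chi_{n-1}$ in $L^1(\mu)$ such that, for $\mu$-almost every $x$ and Lebesgue-almost every direction $v$ at $x$,*
$$\lim_{t\to+\infty}\tfrac1t\log s_i(H(v,t))=\chi_i(x).$$
*They are constant if $T$ is extremal.*
4. *$\mu(X^*)=2\pi\langle T,c_1(K_{\mathcal F})\rangle$ and $\int\sum_i\chi_i\,d\mu=-2\pi\langle T,c_1(\det N)\rangle$.*

**Corollary C.** *Let $\mathcal F$ be a foliation by curves of degree $d\ge2$ on $\mathbb P^n$, with hyperbolic singularities and no invariant algebraic curve. Then Theorems A and B apply, and for every harmonic current*
$$\chi_1+\dots+\chi_{n-1}=-\frac{d+n}{d-1}\qquad\mu\text{-almost everywhere}.$$

By Lins Neto–Soares [LS], the corollary covers an open dense set of foliations of each degree $d\geq 2$.

The theorems require neither projectivity nor a Kähler metric. The exact rate in Theorem A(3) appears to be new even on $\mathbb P^2$. On projective surfaces, [N1] also allows some foliations that have cycles; we do not treat those. Our proofs do not use [N1].

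### Method

We follow the scheme of Bonatti–Gómez-Mont–Vila-Freyer [BGV] for Riccati foliations. They reduce integrability of the holonomy over the foliated geodesic flow to a moment condition on the boundary of each cusp [BGV, Proposition 5.2]. The moment measures how close an entering orbit is to the orbits that never come back.

Here singular points play the role of cusps, and separatrices play the role of the orbits that never come back. Section 3 proves the corresponding reduction. The result of [BGV] also shows that some global hypothesis is needed. If an invariant compact curve contains a separatrix, its monodromy at that puncture has eigenvalues off the unit circle, so the cocycle over the curve is not integrable [BGV, Theorem 4].

In [BGV] the boundary measure is explicit. Here it is unknown, and we must prove that it is regular. We do this with an energy inequality in Section 4. The idea that the absence of invariant measures forces regularity through an energy comes from work of Gorodetski–Kleptsyn–Monakov [GKM] and Monakov [M] on random diffeomorphisms.

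## 2. Preliminaries

All singularities are assumed hyperbolic, and $T$ has mass one. The constants $c,C>0$ may change from line to line and do not depend on $T$. The absence of cycles is not used in Sections 2 and 3.

### 2.1. Coordinates

Let $Z$ generate $\mathcal F$ near $p\in E$. No ratio $\lambda_i/\lambda_j$ with $i\neq j$ is a positive integer. The Briot–Bouquet theorem therefore gives invariant holomorphic curves $\gamma_j(t)=te_j+O(t^2)$ tangent to the eigendirections. After the coordinate change $z\mapsto\sum_j\gamma_j(z_j)$, the axes are invariant.

Then $Z_j-\lambda_jz_j$ lies in the ideal generated by $z_j^2$ and the products $z_az_b$ with $a\ne b$. Hence $|Z_j/z_j-\lambda_j|\le C\|z\|$ whenever $z_j\neq0$ is one of the two coordinates of largest modulus. After a dilation, the chart contains the closed unit polydisc, and there
$$|Z_j/z_j-\lambda_j|\le\epsilon_0\quad\text{if $z_j\ne0$ is one of the two largest coordinates.} \tag{2.1}$$
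Here $\epsilon_0>0$ depends only on the eigenvalues and is fixed in Lemma 3.1. At a linearizable point we take $Z$ linear. The charts are chosen disjoint.

Fix a smooth function $\sigma:X^*\to[1,\infty)$ that equals $-\log\|z\|$ on the balls $\|z\|\le e^{-2}$ and is less than $2$ elsewhere. By Gronwall's inequality, if $\sigma(x)\ge2$, the complex flow $\phi_w(x)$ of $Z$ is defined for $|w|<c\sigma(x)$.

### 2.2. Cylindrical ends

Let $J_p$ be the map $(\log\|z\|,z/\|z\|)$, multiplied by a cutoff equal to one near $p$. The tensor $\sum_pJ_p^*g_{\rm eucl}$ equals $\|dz\|^2/\|z\|^2$ near $E$. So its anti-Hermitian part $g^-$ has compact support in $X^*$.

For large $A$, the tensor $Ag_X-g^-$ is a Riemannian metric on $X$. Let $J_0$ be a smooth isometric embedding of this metric in a Euclidean space, given by Nash's theorem. Then
$$\iota=(J_0,(J_p)_{p\in E}):X^*\to\mathbb R^M$$
is a proper embedding. The induced metric $g$ is Hermitian, $g\asymp e^{2\sigma}g_X$, and $|Z|_g\asymp1$.

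We identify $X^*$ with its image and write $B(x,r)=\{y\in X^*:|x-y|<r\}$. After multiplying $\iota$ by a large constant, every $x\in X^*$ is the centre of a holomorphic flow box $\Phi_x:\mathbb D\times\mathbb B^{n-1}\to X^*$, with plaques $\Phi_x(\mathbb D\times\{a\})$, such that:

* $\Phi_x$, as a map into $\mathbb R^M$, is $C$-bi-Lipschitz, and its derivatives of orders one to three are bounded by $C$;
* $B(x,1)\subset\Phi_x(\frac14\mathbb D\times\mathbb B^{n-1})$.

On compact subsets of $X^*$ this is clear. Near $p$, put $z=\rho z'$ with $\frac12<\|z'\|<2$ and let $\rho\to0$. The fields $\rho^{-1}Z(\rho z')$ converge to the linear part of $Z$, which has no zero there. Up to translation, the maps $\iota(\rho z')$ converge smoothly to an embedding. Also, points with close images are close in $X$, so near $p$ they have close values of $\log\|z\|$ and $z/\|z\|$. Thus compactness applies again.

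Let $\pi_y$ be the orthogonal projection of $\mathbb R^M$ onto the tangent plane of the leaf at $y$, and let $\pi_y^\perp=1-\pi_y$. The map $y\mapsto\pi_y$ is Lipschitz, and the leaves have bounded mean curvature.

The symbols $\nabla,\operatorname{div},\Delta,dA$ refer to the leaves with the metric $g$. The function $\sigma$ is Lipschitz, and $|\Delta\sigma|\le C$. Moreover
$$\Delta\sigma\le0,\qquad|\nabla\sigma|^2-\Delta\sigma\ge c\qquad\text{on }\{\sigma\ge2\}. \tag{2.2}$$
Indeed, $\log\|z\|$ is plurisubharmonic, and
$$e^{-2\sigma}(4|\nabla\sigma|^2-2\Delta\sigma)=\Delta\|z\|^2\asymp\|z\|^2.$$

### 2.3. The measure $m$

In a flow box, $T=\int h_a[P_a]\,d\nu(a)$, where $h_a$ is a positive harmonic function on the plaque $P_a$. It is constant if $T$ is closed. The decomposition is unique up to multiplying $h_a$ and dividing $\nu$ by a function of $a$ (see [DNS1, §2]). Consequently almost every $h_a$ continues to a positive harmonic function on the universal cover of its leaf.

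Put
$$m=T\wedge dA,\qquad b=\nabla\log h_a.$$
Then $m$ is a Radon measure on $X^*$ with $\|T\|\asymp e^{-2\sigma}m$, and the leafwise vector field $b$ is defined $m$-almost everywhere. Harnack's inequality on plaques and on the flow discs $|w|<c\sigma(x)$ gives
$$|b|\le C/\sigma. \tag{2.3}$$

Let $V$ be a smooth leafwise vector field and $f$ a smooth function, both with compact support in $X^*$. Integration by parts on plaques gives
$$\int(\operatorname{div}V+b\cdot V)\,dm=0,\qquad\int b\cdot\nabla f\,dm=0. \tag{2.4}$$
Put $Lf=\Delta f+2b\cdot\nabla f$, so that $\Delta(fh_a)=h_aLf$. For a locally bounded Borel function $u$ that is leafwise smooth, with $\Delta u$ locally bounded,
$$\int f\,\Delta u\,dm=\int u\,Lf\,dm. \tag{2.5}$$
The same holds for continuous leafwise superharmonic $u$. In that case $(-\Delta u)m$ denotes the positive measure defined plaque by plaque by the Riesz measures of $u$.

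### 2.4. Densities

For $t\ge0$ define
$$D_t(x)=e^{2t}m(B(x,e^{-t})),\qquad
\varepsilon_t(x)=e^{2t}\int_{B(x,e^{-t})}\big(e^{-t}+e^t|\pi_y^\perp(x-y)|\big)\,dm(y).$$

**Lemma 2.1.** *There is $\tau>0$ such that, for all $x\in X^*$ and $s\ge0$:*

1. *$D_t(x)\le CD_s(x)$ for $t\ge s$;*
2. *$\int_{s+\tau}^\infty\varepsilon_t(x)\,dt\le CD_s(x)$;*
3. *$D_{s+\tau}(x)^2\le C\int_{B(x,1)}D_s\,dm$.*

*Proof.* In the box $\Phi_x$, Harnack's inequality gives $m\asymp\mathrm{Leb}\otimes\nu_x$ on $\frac12\mathbb D\times\mathbb B^{n-1}$, where $d\nu_x(a)=h_a(0)\,d\nu(a)$. Hence
$$c\,\nu_x\{|a|<ce^{-t}\}\le D_t(x)\le C\,\nu_x\{|a|<Ce^{-t}\}. \tag{2.6}$$
For large $\tau$ this gives (1) when $t\ge s+\tau$. The range $s\le t\le s+\tau$ is trivial.

For $y=\Phi_x(\zeta,a)$, Taylor's formula along the plaque gives $|\pi_y^\perp(x-y)|\le C(|a|+|\zeta|^2)$. Therefore
$$\varepsilon_t(x)\le C\int_{|a|<Ce^{-t}}(e^{-t}+e^t|a|)\,d\nu_x(a).$$
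For fixed $a$, the integral of $e^{-t}+e^t|a|$ over $\{t\ge0:e^t|a|<C\}$ is bounded. Fubini's theorem and (2.6) give (2).

For (3), consider the tube $\Phi_x\{|\zeta|<c,\ |a|<ce^{-s}\}$ with $c$ small. By (2.6), its measure is at least $c'D_{s+\tau}(x)$ if $\tau$ is large. For each point $y$ of the tube, the ball $B(y,e^{-s})$ contains a disc of radius $ce^{-s}$ in every plaque with $|a|<ce^{-s}$. So $D_s(y)\ge c'D_{s+\tau}(x)$. ∎

## 3. Reduction to a moment on the boundary

Fix $p\in E$ and work in its ball $\{\sigma\ge2\}$. Put $u_j=-\log|z_j|$, and let $R\in[\sigma,\infty]$ be the second smallest of $u_1,\dots,u_n$. Thus $e^{-R}$ is comparable to the coordinate distance to the union of the axes. The smallest $u_j$ is comparable to $\sigma$.

**Lemma 3.1.** *For every sufficiently small $\delta>0$ there is a continuous function $G$ with values in $(0,\infty]$ such that $G\asymp\sigma R^\delta$ and $G$ is leafwise superharmonic off the axes. If $p$ is linearizable, every $\delta\in(0,\delta_p]$ is allowed.*

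*Proof.* **General case.** Let $Q(u,v)=uv(u+v)^{\delta-1}$. This function is symmetric and increasing in each variable, and $Q\asymp\min(u,v)\max(u,v)^\delta$. Put
$$G=\min_{i\ne j}Q(u_i,u_j).$$
The minimum is attained at the two smallest $u_j$, so $G\asymp\sigma R^\delta$.

Each $u_j$ is leafwise harmonic where it is finite. With $a_j=Z_j/z_j$, the Laplacian of $Q(u_i,u_j)$ in the flow time $w$ is
$$Q_{uu}|a_i|^2+2Q_{uv}\operatorname{Re}(a_i\bar a_j)+Q_{vv}|a_j|^2. \tag{3.1}$$
For $\delta=0$ and $(a_i,a_j)=(\lambda_i,\lambda_j)$ this equals
$$-2|v\lambda_i-u\lambda_j|^2/(u+v)^3,$$
which is negative on the compact segment $u+v=1$, $u,v\ge0$. By continuity and homogeneity, (3.1) is negative for all $u,v>0$, provided $\delta$ and $\epsilon_0$ are small and $|a_i-\lambda_i|,|a_j-\lambda_j|\le\epsilon_0$.

At a point off the axes, let $z_i,z_j$ be two largest coordinates. By (2.1), $Q(u_i,u_j)$ is leafwise superharmonic near this point. It dominates $G$, with equality at the point. So $G$ satisfies the local super-mean-value inequality.

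**Linear case.** For each pair $i\ne j$, define $\zeta=\zeta_{ij}(z)\in\mathbb C$ by
$$u_i=-\operatorname{Re}(\lambda_i\zeta),\qquad u_j=-\operatorname{Re}(\lambda_j\zeta).$$
Then $\zeta(\phi_wz)=\zeta(z)+w$. The point $\zeta$ lies in a sector of opening $\omega_{ij}=\pi-|\arg(\lambda_i/\lambda_j)|$. In polar coordinates $(\rho,\vartheta)$ on this sector, with $0<\vartheta<\omega_{ij}$, put
$$G_{ij}=\rho^{1+\delta}\sin(\pi\vartheta/\omega_{ij}),$$
and put $G_{ij}=\infty$ where $z_iz_j=0$. This function is superharmonic, because $1+\delta\le1+\delta_p\le\pi/\omega_{ij}$. It is comparable to $\min(u_i,u_j)\max(u_i,u_j)^\delta$. Take $G=\min G_{ij}$. ∎

Let $\Sigma=\{2\le\sigma\le3\}$ be the boundary shell of the ball.

**Proposition 3.2.** *For $\delta$ as in Lemma 3.1 and $s\ge3$, we have near $p$*
$$m\{s+1\le\sigma\le s+2\}\le C\int_\Sigma\min\big(1,(R/s)^\delta\big)\,dm.$$

*Proof.* Fix a smooth concave nondecreasing function $\eta$ with $\eta(t)=t$ for $t\le0$, constant for $t\ge3$, and with $\eta'>0>\eta''$ on $[1,2]$. Put $\psi_s=s+\eta(\sigma-s)$, so that $0<\psi_s\le\sigma$. By (2.2), $\psi_s$ is leafwise superharmonic, and $-\Delta\psi_s\ge c$ on $\{s+1\le\sigma\le s+2\}$.

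Since $G\ge c\sigma^{1+\delta}$, there is $A$ independent of $s$ such that
$$\psi=\min(\psi_s,As^{-\delta}G)$$
equals $\psi_s$ on $\{\sigma\ge s\}$. The function $\psi$ is continuous and leafwise superharmonic. It equals a constant $\psi(p)$ near $p$. On $\Sigma$ it satisfies $0\le\psi\le C\min(1,(R/s)^\delta)$.

Fix a smooth cutoff $\xi\geq 0$ that vanishes near $\{\sigma\le2\}$ and equals one on $\{\sigma\ge3\}$. Apply (2.4) to $V=\nabla\xi$ and use $dd^cT=0$ on all of $X$. This gives
$$\int L\xi\,dm=-\int\Delta\xi\,dm=0.$$
Formula (2.5) applies to $f=\xi$ and $u=\psi-\psi(p)$, because $u$ vanishes near $p$. Hence
$$c\,m\{s+1\le\sigma\le s+2\}\le\int\xi(-\Delta\psi)\,dm=-\int\psi\,L\xi\,dm\le C\int_\Sigma\psi\,dm.\qquad∎$$

## 4. An energy inequality

From here until the end of Section 6, assume that there is no foliation cycle.

**Lemma 4.1.** *There are a function $F=A+\sigma^{1/2}$, with $A\geq1$ constant, and a smooth leafwise vector field $W$, Lipschitz and satisfying $|W|\le Ce^{-\sigma}$, such that $U=W-\frac12\nabla F$ satisfies*
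$$\operatorname{div}U-|W|^2/F\ge c\,\sigma^{-3/2}\quad\text{on }X^*.$$

*Proof.* We use Sullivan's duality argument [S]. Let $\mathcal V$ be the compact set of $g_X$-unit vectors that are tangent to $\mathcal F$ or based at $E$. Consider the subspace of $C(\mathcal V)$ consisting of the functions $v\mapsto d\alpha(v,iv)$, where $\alpha$ is a smooth real 1-form on $X$.

If this subspace contained no strictly positive function, the Hahn–Banach theorem would give a probability measure on $\mathcal V$ annihilating it. That measure would define a nonzero positive closed current tangent to $\mathcal F$. Such a current has no mass at points, so it would be a foliation cycle. Hence some $d\alpha$ is strictly positive on all leaves.

Define $W_0$ by $i_{W_0}dA=\alpha$ on leaves. Then $W_0$ is Lipschitz, $|W_0|\le Ce^{-\sigma}$, and $\operatorname{div}W_0>0$. By (2.2), on $\{\sigma\ge2\}$,
$$-\Delta\sigma^{1/2}=\tfrac12\sigma^{-1/2}(-\Delta\sigma)+\tfrac14\sigma^{-3/2}|\nabla\sigma|^2\ge c\sigma^{-3/2}.$$
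The set $\{\sigma\le2\}$ is compact. So if $W$ is a large multiple of $W_0$, then $\operatorname{div}U\ge2c'\sigma^{-3/2}$ everywhere, for some $c'>0$. Finally choose $A$ so large that $|W|^2/A\le c'\sigma^{-3/2}$. ∎

Fix a nonzero smooth radial function $\varphi_0\ge0$ on $\mathbb R^M$, supported in the open ball of radius $1/2$. Put $\varphi=\varphi_0*\varphi_0$ and
$$k_t(u)=e^{2t}\varphi(e^tu),\qquad K_tf(x)=\int k_t(x-y)f(y)\,dm(y),\qquad\Theta_t=K_t1.$$
The operator $K_t$ acts componentwise on $\mathbb R^M$-valued functions. It is symmetric, and it is positive semidefinite because $\varphi$ is a convolution square. The function $\Theta_t$ is smooth. After increasing $\tau$,
$$cD_{t+\tau}\le\Theta_t\le CD_t,\qquad e^{-t}\Theta_t\le C\varepsilon_t. \tag{4.1}$$

**Lemma 4.2.** *For all $x$ and $t\geq0$, $\ |\nabla\Theta_t(x)-\pi_xK_tb(x)|\le C\varepsilon_t(x)$.*

*Proof.* Let $v$ be a unit vector tangent to the leaf at $x$, and put $V(y)=\pi_yv$. Then $b\cdot V=b\cdot v$. Applying (2.4) to the field $y\mapsto k_t(x-y)V(y)$ gives
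$$v\cdot\nabla\Theta_t(x)-v\cdot K_tb(x)=\int\Big(\operatorname{grad}k_t(x-y)\cdot\pi_y^\perp v+k_t(x-y)\operatorname{div}V(y)\Big)dm(y),$$
where $\operatorname{grad}$ is the Euclidean gradient.

On $B(x,e^{-t})$ we have $|\pi_y^\perp v|\le Ce^{-t}$. The divergence of $V$ is the scalar product of $v$ with the mean curvature vector of the leaf. That vector is bounded and normal, so $|\operatorname{div}V|\le Ce^{-t}$.

Since $\varphi$ is smooth and radial, $\operatorname{grad}k_t(u)$ is $u$ times a scalar bounded by $Ce^{4t}$. So the first term of the integrand is at most $Ce^{3t}|\pi_y^\perp(x-y)|$ in absolute value, and the second is at most $Ce^t$. ∎

The idea of the next proof is that the measure $\Theta_tm$ behaves as if it had density $h_a^2$ on plaques. This density is subharmonic, and we test that fact against Lemma 4.1.

**Proposition 4.3.** *There is $\Lambda_0$ such that, for all $t\ge0$ and $\Lambda\ge\Lambda_0$,*
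$$\int\sigma^{-3/2}\Theta_t\,dm\le C\int_{\sigma\ge\Lambda}\sigma^{-3/2}\Theta_t\,dm+C\Lambda\int\sigma^{-3/2}\varepsilon_t\,dm.$$

*Proof.* We drop the index $t$ from $K$ and $\Theta$. Let $\xi=\xi_0(\sigma/\Lambda)$, where $\xi_0$ is a fixed smooth cutoff with values in $[0,1]$, equal to one on $(-\infty,1]$ and zero on $[2,\infty)$. Put
$$f=\xi\sqrt F,\qquad Y=\xi W/\sqrt F,\qquad V=\xi^2U.$$
These are Lipschitz uniformly in $\Lambda$. For large $\Lambda$, the unit neighbourhoods of their supports lie in $\{\sigma\le3\Lambda\}$. By (2.3),
$$f|b|+F|b|+|Y|+|U|\le C\sigma^{-1/2}. \tag{4.2}$$
Write $\approx$ for equality up to an error bounded by $C\mathcal R$, where
$$\mathcal R=\int_{\sigma\le3\Lambda}\sigma^{-1/2}\varepsilon_t\,dm.$$

*Step 1: positivity.* We have
$$0\le\int(fb+Y)\cdot K(fb+Y)\,dm=\int\big(fb\cdot K(fb)+2fb\cdot KY+Y\cdot KY\big)dm.$$
The Lipschitz bounds and (4.1) give
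$$|K(fb)-fKb|+|KY-\Theta Y|\le Ce^{-t}\Theta\le C\varepsilon_t.$$
By (4.2), Lemma 4.2, and the second identity of (2.4) applied to $f^2\Theta$,
$$\int fb\cdot K(fb)\,dm\approx\int f^2b\cdot Kb\,dm\approx\int f^2b\cdot\nabla\Theta\,dm=-\int\Theta\,b\cdot\nabla(f^2)\,dm.$$
In the other two terms we may replace $KY$ by $\Theta Y$. Since $2fY-\nabla(f^2)=2V-F\nabla(\xi^2)$, we obtain
$$0\le\int\Theta\Big(2b\cdot V-Fb\cdot\nabla(\xi^2)+\xi^2|W|^2/F\Big)dm+C\mathcal R. \tag{4.3}$$

*Step 2: symmetry.* By Lemma 4.2, the symmetry of $K$, and the Lipschitz bound on $V$,
$$\int V\cdot\nabla\Theta\,dm\approx\int V\cdot Kb\,dm=\int b\cdot KV\,dm\approx\int\Theta\,b\cdot V\,dm.$$
The first identity of (2.4), applied to $\Theta V$, now gives
$$2\int\Theta\,b\cdot V\,dm\approx-\int\Theta\operatorname{div}V\,dm.$$

*Step 3.* Substituting in (4.3),
$$\int\Theta\,\xi^2\big(\operatorname{div}U-|W|^2/F\big)dm\le-\int\Theta\,(U+Fb)\cdot\nabla(\xi^2)\,dm+C\mathcal R.$$
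By Lemma 4.1, the left side is at least $c\int_{\sigma\le\Lambda}\sigma^{-3/2}\Theta\,dm$. On the right, use (4.2), the bound $|\nabla(\xi^2)|\le C\sigma^{-1}\mathbf 1_{\sigma\ge\Lambda}$, and $\mathcal R\le3\Lambda\int\sigma^{-3/2}\varepsilon_t\,dm$. ∎

## 5. Proof of Theorem A

For $\beta\ge0$, consider the statement
$$m\{s\le\sigma\le s+1\}\le Cs^{-\beta}\quad\text{for all }s\ge1. \tag{$H_\beta$}$$
Proposition 3.2 gives $(H_0)$.

**Lemma 5.1.** *If $(H_\beta)$ holds, then $D_t(x)\le C_Kt^{-\beta-1/4}$ for $t\ge1$ and $x$ in any compact set $K\subset X^*$.*

*Proof.* Put $I(t)=\int\sigma^{-3/2}D_t\,dm$ and $\ell=\frac12+2\beta$. Lemma 2.1(1) and $(H_\beta)$ give $D_t\le CD_0\le C\sigma^{-\beta}$. Hence $I$ is bounded, and
$$\int_{\sigma\ge\Lambda}\sigma^{-3/2}\Theta_t\,dm\le C\Lambda^{-\ell}.$$

Let $s\ge2\tau$, and average Proposition 4.3 over $t\in[s+\tau,2s+\tau]$. For these $t$ we have $D_{3s}\le C\Theta_t$. Lemma 2.1(2) bounds the integral of the errors over all these scales, so
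$$I(3s)\le C\Lambda^{-\ell}+C_1\frac\Lambda sI(s).$$
Take $\Lambda=\epsilon s$, where $C_1\epsilon\,3^\ell=\frac12$. For all large $s$,
$$(3s)^\ell I(3s)\le C+\tfrac12s^\ell I(s).$$
Iterating gives $I(s)\le Cs^{-\ell}$. By Lemma 2.1(3), $D_{s+\tau}(x)^2\le C_KI(s)$ for $x\in K$. ∎

Fix $\delta$ for which Lemma 3.1 holds at every singular point, and suppose that $(H_\beta)$ holds. In each shell, the set $\Sigma\cap\{R>t\}$ lies within distance $Ce^{-t}$ of the axes. It is therefore covered by $Ce^{2t}$ balls of radius $e^{-t}$ centred in $\Sigma$. Lemma 5.1 gives
$$m(\Sigma\cap\{R>t\})\le Ct^{-\beta-1/4}.$$

Put $\beta'=\min(\delta,\beta+\frac18)$. Then $\int_\Sigma R^{\beta'}dm\le C$. Since $\min(1,(R/s)^\delta)\le(R/s)^{\beta'}$, Proposition 3.2 gives $(H_{\beta'})$.

Starting from $(H_0)$, we reach $(H_\delta)$ in finitely many steps. As $\|T\|\asymp e^{-2\sigma}m$, this proves part (1). Lemma 5.1 with $\beta=\delta$ proves part (2). In the linearizable case, Lemma 3.1 allows $\delta=\min_p\delta_p$.

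For part (3), let $n=2$. Hyperbolic singularities are then linearizable, by Poincaré's theorem. At a point outside $\operatorname{supp}T$, the left side of Proposition 3.2 vanishes for large $s$. So the argument above gives the upper bound with exponent $\delta_T$.

For the lower bound, take $p\in E\cap\operatorname{supp}T$. By part (2), $T$ has no mass on the axes. With $\zeta=\zeta_{12}$ as in Lemma 3.1, the map
$$z\mapsto\big(\zeta(z),\phi_{-\zeta(z)}(z)\big)$$
identifies the bidisc minus the axes with $S\times\mathbb T^2$, where $S$ is a sector of opening $\pi-\theta_p$. There $T=\int h_a[S\times\{a\}]\,d\nu(a)$, with $\nu\ne0$.

The power $1+\delta_p$ maps $S$ onto a half-plane. Fix $\zeta_0\in S$ and a closed subsector of $S$ with nonempty interior. Harnack's inequality in the half-plane gives
$$h_a(\zeta)\ge c\,h_a(\zeta_0)|\zeta|^{-1-\delta_p}$$
on the subsector, for $|\zeta|\ge1$. Far out in the subsector, $\sigma\asymp|\zeta|$. Since $\sigma$ has bounded gradient, the part where $s\le\sigma\le s+1$ has area at least $cs$. Hence $m\{s\le\sigma\le s+1\}\ge c_Ts^{-\delta_p}$ for large $s$, which gives the lower bound. ∎

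## 6. Proof of Theorem B

### 6.1. The Poincaré metric and integrability

We first show that the leaves are hyperbolic and that
$$g_P\asymp\sigma^{-2}g. \tag{6.1}$$
This estimate is known for Brody hyperbolic foliations (see [DNS2], [Ba]). We include the short argument.

The $g_X$-norms of $f'(0)$ are uniformly bounded over all holomorphic maps $f$ from $\mathbb D$ into leaves. Otherwise Brody's lemma would give a nonconstant entire curve tangent to $\mathcal F$, and an Ahlfors current of this curve would be a foliation cycle. So the leaves are hyperbolic, and $g_P\ge cg_X$ on leaves.

It also follows that if $\sigma(f(0))\ge3$, then $f$ maps a disc of fixed radius into $\{\sigma>2\}$. There, by (2.2), the metric $\sigma^{-1}|dw|$ has curvature
$$\sigma\Delta_w\sigma-|\nabla_w\sigma|^2\le-c.$$
The Ahlfors–Schwarz lemma gives $g_P\ge c\sigma^{-2}g$. The reverse inequality is the Schwarz lemma on plaques and on the flow discs $|w|<c\sigma(x)$. This proves (6.1).

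Thus $\mu\asymp\sigma^{-2}m$, and $(H_\delta)$ gives
$$\int\sigma^q\,d\mu\le C\sum_{j\ge1}j^{q-2-\delta}<\infty\qquad(q<1+\delta).$$
This is part (1).

Near $E$, holonomy is induced by the derivative of the flow of $Z$. Gronwall's inequality there, and compactness elsewhere, give $\log\|H_\gamma^{\pm1}\|\le C\operatorname{length}_g(\gamma)$. By (6.1), $\log\sigma$ is leafwise Lipschitz for $g_P$. So a path from $x$ of Poincaré length at most $\ell$ satisfies
$$\log^+\|H_\gamma^{\pm1}\|\le Ce^{C\ell}\sigma(x). \tag{6.2}$$
This proves the first assertion of part (2).

Holonomy depends only on the homotopy class of a path. The maximal displacement of hyperbolic Brownian motion up to time one has all exponential moments. By (6.2), the expectation of $\sup_{t\le1}\log^+\|H^{\pm1}_{\gamma|[0,t]}\|$ over Brownian paths from $x$ is therefore at most $C\sigma(x)$. This function is $\mu$-integrable, which completes part (2).

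### 6.2. Exponents of the foliated geodesic flow

We lift $\mu$ to the leafwise unit tangent bundle, following Bakhtin–Martínez [BM]. The Poincaré metric is Borel [DNS1, Proposition 3.1], so the objects below are measurable.

In a flow box, lift each plaque to the universal cover $\mathbb D$ of its leaf. Write the Herglotz representation
$$h_a=\int_{\partial\mathbb D}\mathcal P_\omega\,d\rho_a(\omega),$$
where $\mathcal P_\omega$ is the Poisson kernel. The field $v_\omega=-\nabla^{g_P}\log\mathcal P_\omega$ is the unit field pointing away from $\omega$. Define $\mu^+$ over the box as the image of
$$\mathcal P_\omega(y)\,dA_P(y)\,d\rho_a(\omega)\,d\nu(a)$$
under $(y,\omega,a)\mapsto v_\omega(y)$.

By uniqueness of the Herglotz representation, these local definitions agree. The measure $\mu^+$ projects to $\mu$, and its conditional measure over a point has barycentre $-\nabla^{g_P}\log h_a$.

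In half-plane coordinates $y_1+iy_2$ with $\omega=\infty$, the measure $\mathcal P_\omega dA_P$ is a multiple of $dy_1\,dy_2/y_2$. It is preserved by the geodesic flow $y_2\mapsto e^{-t}y_2$ and by the unstable horocycle flow $y_1\mapsto y_1+ty_2$. Hence $\mu^+$ is invariant under the affine group generated by these two flows.

By (6.2) and part (1), Oseledets' theorem applies. For $\mu^+$-almost every $v$, the limits
$$\chi_i(v)=\lim_{t\to+\infty}t^{-1}\log s_i(H(v,t))$$
exist, and they define integrable flow-invariant functions. By Birkhoff's theorem, also $\sigma(\gamma_v(t))=o(t)$ along the geodesic $\gamma_v$.

These two properties, and the values $\chi_i$, depend only on the forward endpoint of the geodesic in the universal cover. Indeed, two asymptotic geodesics eventually stay within distance one after a time shift. By (6.2), the holonomy between them and its inverse have logarithmic norm $o(t)$.

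By Mautner's lemma, a function invariant under the geodesic flow is almost everywhere invariant under the affine group. So for $\mu^+$-almost every $v$, Haar-almost every vector in its affine orbit has the two properties above and the same exponents as $v$. The forward endpoints of these vectors form a set of full Lebesgue measure in the circle. Thus, at every point of that leaf, Lebesgue-almost every direction has exponents $\chi_i(v)$. This defines the leafwise constant functions of part (3).

The restriction of $T$ to a saturated Borel set is positive and $dd^c$-closed on $X^*$. On a compact manifold, a positive current of bidimension $(1,1)$ that is $dd^c$-closed off a finite set is $dd^c$-closed everywhere [DNS1, Lemma 2.5]. So the restriction is a harmonic current. In particular, the $\chi_i$ are constant when $T$ is extremal.

### 6.3. The cohomological formulas

Let $\xi_\Lambda=\xi_0(\sigma/\Lambda)$ be the cutoff of Section 4. By $(H_\delta)$,
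$$\int\big(|\nabla\xi_\Lambda|+|L\xi_\Lambda|\big)dm\le\frac C\Lambda\,m\{\Lambda\le\sigma\le2\Lambda\}\le C\Lambda^{-\delta}. \tag{6.3}$$

Choose smooth metrics $|\cdot|_0$ on the line bundles $K_{\mathcal F}^{-1}$ and $\det N$ over $X$. Write $c_1$ for the corresponding Chern forms.

By (6.1), the function $u=\log(|\cdot|_P/|\cdot|_0)$ equals $-\log\sigma+O(1)$. On leaves, $\Delta u\,dA=dA_P-2\pi c_1(K_{\mathcal F})$. By (2.5) and (6.3),
$$\Big|\int\xi_\Lambda\Delta u\,dm\Big|\le C\Lambda^{-\delta}\log\Lambda\longrightarrow0.$$
Hence $\mu(X^*)=2\pi\langle T,c_1(K_{\mathcal F})\rangle$.

Let $e$ be a local holonomy-invariant holomorphic frame of $\det N$ on $X^*$. The leafwise field $\kappa=\nabla\log|e|_0$ does not depend on $e$, and
$$\operatorname{div}\kappa\,dA=-2\pi c_1(\det N).$$
The field $\kappa$ is bounded. Indeed, near $p$ the form $\Omega=i_Z(dz_1\wedge\dots\wedge dz_n)$ is a frame of the dual line bundle across $p$, and its Lie derivative along $Z$ is $(\sum_j\partial_jZ_j)\Omega$. By (2.4),
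$$-\int\xi_\Lambda\,b\cdot\kappa\,dm=-2\pi\langle T,\xi_\Lambda c_1(\det N)\rangle+\int\kappa\cdot\nabla\xi_\Lambda\,dm. \tag{6.4}$$

The logarithm of the ratio between $|\cdot|_0$ and the quotient metric on $\det N$ is $O(\sigma)$. So for $\mu^+$-almost every $v$,
$$\log|\det H(v,t)|=\int_0^t\kappa\cdot\dot\gamma_v(s)\,ds+o(t).$$
The function $\kappa\cdot v=O(\sigma)$ is $\mu^+$-integrable. Birkhoff's theorem, the barycentre formula and conformal invariance give
$$\int\sum_i\chi_i\,d\mu=\int\kappa\cdot v\,d\mu^+=-\int b\cdot\kappa\,dm.$$
The last integral converges absolutely, by (2.3) and $(H_\delta)$. Letting $\Lambda\to\infty$ in (6.4) and using (6.3) proves part (4). ∎

## 7. Proof of Corollary C

On $\mathbb P^n$ we have $K_{\mathcal F}=\mathcal O(d-1)$ and $\det N=\mathcal O(d+n)$.

The absence of foliation cycles is a theorem of Brunella [Br]. For completeness we derive it from Section 3, without assuming linearizability.

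Suppose that $T$ is a cycle. If it had mass on a local axis, its Lelong number would be bounded below by a positive constant along a plaque. Siu's theorem on analyticity of the upper level sets of Lelong numbers would then give an invariant algebraic curve. So $R<\infty$ almost everywhere.

By Proposition 3.2 and dominated convergence, $m\{s\le\sigma\le s+1\}\to0$. Hence $\int|\nabla\xi_\Lambda|\,dm\to0$. Identity (6.4) does not use the absence of cycles, and here $b=0$. It follows that $\langle T,c_1(\mathcal O(d+n))\rangle=0$, which is impossible for a nonzero positive current.

Thus Theorems A and B apply. Apply Theorem B(4) to the restriction of a harmonic current to an arbitrary saturated Borel set $Y$. This gives
$$\int_Y\Big(\sum_i\chi_i+\frac{d+n}{d-1}\Big)d\mu=0.$$
The integrand is leafwise constant, so it vanishes almost everywhere. ∎
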